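\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{TT}{Theorem}[section]
\newtheorem{LL}[TT]{Lemma}
\newtheorem{CC}[TT]{Corollary}
\newtheorem{PP}[TT]{Proposition}
\newtheorem{DD}[TT]{Definition}
\newtheorem{RR}[TT]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\eps}{\varepsilon}

\title{Families of nearby Lagrangians with non-trivial parametrised Whitehead torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Courte and Porcelli proved that the parametrised Whitehead torsion $w$ of a family of closed exact Lagrangians in $T^*M$ is $\chi(M)$ times a family of $h$-cobordisms on a point. We study which $h$-cobordisms occur. For every $M$, the image of $w$ on $\pi_k$ lies in $\chi(M)$ times a finite group, which is zero for $k\leq 8$ and which, away from $2$, consists of the duality-invariant classes. If $M$ is a sphere of large dimension, or fibres over one, the image is exactly this subgroup.

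In particular $w$ is not always trivial. For large even $n$, there is a family over $S^{21}$ of Lagrangian spheres in $T^*S^n$, all Hamiltonian isotopic to the zero section, which is non-trivial as a smooth fibre bundle.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

Fix a closed connected manifold $M$ and write $\cL(M)$ for the space of \emph{nearby Lagrangians}, that is, closed connected exact Lagrangian submanifolds of $T^*M$. The projection $g:L\to M$ of a nearby Lagrangian is a homotopy equivalence \cite{Ab,Kr}, and a simple one \cite{AK}. For families, the failure of simplicity is measured by the parametrised Whitehead torsion
\[w:\cL(M)\to\cH(M),\]
with values in the space of stable $h$-cobordisms on $M$.

Let $p:\cH(\pt)\to\cH(M)$ be the product with $M$, and let $i:\cH(\pt)\to\cH(M)$ be induced by the inclusion of a point. Courte and Porcelli \cite[Theorems 1.2 and 1.5]{CP} showed that, on any finite complex, $w$ is homotopic to $p\circ\delta$ for some map $\delta$ to $\cH(\pt)$, and that $p$ is homotopic to $\chi(M)\cdot i$. Thus $w$ vanishes on $\pi_0$ and $\pi_1$, and on all homotopy groups if $\chi(M)=0$. This leaves open whether $w$ can ever be non-zero. The recent counterexample to the nearby Lagrangian conjecture \cite{OAI} does not decide the question, as its base $S^9\times S^{N-1}$ has Euler characteristic zero.

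Let $\iota$ be the duality involution on $\pi_k\cH(\pt)$, normalised as in Section~\ref{sec:hcob}.

\begin{TT}\label{thm:main}
For each $k\geq1$ there are an integer $n_k$ and a finite subgroup $\cN_k\subset\pi_k\cH(\pt)$, with
\[\operatorname{im}(1+\iota)\subset\cN_k\subset\ker(1-\iota),\]
such that the following hold for every closed connected manifold $M$.
\begin{enumerate}
\item For any basepoint, $w_*\pi_k\cL(M)\subset\chi(M)\cdot i_*\cN_k$.
\item Suppose $M$ is the total space of a smooth fibre bundle over $S^n$ with $n\geq n_k$, for instance $M=S^n$ or $M=S^n\times M'$. Then, with the zero section as basepoint,
\[w_*\pi_k\cL(M)=\chi(M)\cdot i_*\cN_k.\]
\end{enumerate}
\end{TT}

The group $\cN_k$ is the image of a homomorphism $\Nm:\pi_k\cT\to\pi_k\cH(\pt)$ which we call the \emph{norm}. Here $\cT$ is Waldhausen's space of tubes. The norm is also defined for the twisted tubes that describe twisted generating functions at infinity, and part (1) comes from the following formula for the map $\delta$.

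\begin{TT}\label{thm:formula}
Let $B$ be a compact manifold and $\varphi:B\to\cL(M)$ a family of nearby Lagrangians. Let $\fq$ be the twisted tube over $B$ obtained by restricting a twisted generating function of the family to a point of $M$. Then $w\circ\varphi$ is homotopic to $p\circ\Nm(\fq)$.
\end{TT}

\begin{CC}\label{cor:vanish}
For every $M$, the map $w$ has finite image on each homotopy group, and it is trivial on $\pi_k$ for $k\leq8$.
\end{CC}

\begin{RR}
We do not know whether equality holds in Theorem~\ref{thm:main} for all $M$ of large dimension, for example for tori or complex projective spaces of large dimension when $\chi(M)\neq0$, as in the latter case. We also do not compute the $2$-primary part of $\cN_k$ for $k>8$.
\end{RR}

\subsection{Applications to Lagrangian monodromy}

Let $\cL_0(M)$ be the component of the zero section. Regarding a family of Lagrangians as a smooth bundle gives a monodromy homomorphism $\pi_k\cL_0(M)\to\pi_{k-1}\Diff(M)$. The known results on it, such as those of \cite{CP} for tori, are restrictions on its image. We show that it can be non-zero for spheres.

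\begin{CC}\label{cor:nonzero}
Let $\ell$ be a prime dividing the numerator of the Bernoulli number $B_{2j}$, where $2\leq 2j\leq\ell-3$, and put $k=4j-3$. For all large even $n$, the group $w_*\pi_k\cL_0(S^n)$ contains an element of order $\ell$, and the monodromy
\[\pi_k\cL_0(S^n)\to\pi_{k-1}\Diff(S^n)\]
is non-zero. This applies to $\ell=691$ and $k=21$, and to infinitely many other degrees $k$.
\end{CC}

So the hypothesis $\chi(M)=0$ cannot be removed from the vanishing theorem \cite[Corollary 1.6]{CP}, and $\cL_0(S^n)$ is not contractible for large even $n$.

\subsection{Methods and earlier work}

Our proof of Theorem~\ref{thm:formula} follows the Morse-theoretic argument of \cite[Section 5]{CP} and uses the twisted generating functions of \cite{ACGK,AACK}. The new point is to keep track of a canonical trivialisation of the difference function at infinity. Related duality arguments for tubes appear in \cite{AACK}.

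The main work is Theorem~\ref{thm:main}(2). \'Alvarez-Gavela, Igusa and Sullivan \cite{AIS} realised tubes by Legendrians. In \cite{OAI} a family of tubes $q$ over $S^9$ is realised by one embedded Lagrangian, using a coupling $q(v)-\langle x,v\rangle$ which is our starting point too. There the branches are separated by rescaling along $S^9$, with $q$ made standard at the critical points of the scale. We need a family of tubes that is non-trivial over every point of the base, so we cancel the double points instead. To do this we trade fibre variables for base variables, in the spirit of \cite{EG}, until the double points are the critical points of a function. They then form an $h$-cobordism, which we trivialise by changing the smooth structure of the family.

\section{Families of $h$-cobordisms}\label{sec:hcob}

Throughout, $B$ is a compact connected manifold and a \emph{family} is a smooth bundle over $B$. Maps and homotopies are fibrewise, the parameter $b\in B$ is usually omitted, and corners are smoothed implicitly. We write $\cH_B(M)=[B,\cH(M)]$, an abelian group. A \emph{thickening} of a family of compact manifolds is obtained by passing to disc bundles and by attaching or removing collars.

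\subsection{Classes and duality}

Let $W$ be a family of $h$-cobordisms on a family $V$ of compact manifolds with a map $V\to M$. By functoriality it has a class $[W]\in\cH_B(M)$: one embeds $V$ in $M\times D^s$, extends the normal disc bundle over $W$, and attaches the result to a trivial $h$-cobordism \cite{Wal,GIMM}. When no map is specified, $M$ is a point. We use the following known facts.
\begin{enumerate}
\item[(H1)] The class is additive under stacking. It is unchanged by passing to disc bundles, or by extending $W$ trivially to a larger base.
\item[(H2)] For a compact manifold $P$, the $h$-cobordism $W\times P$ on $(V\times P)\cup(W\times\partial P)$ has class $\chi(P,\partial P)[W]$ \cite[Theorem 3.1]{CP}.
\item[(H3)] There is $r_0=r_0(\dim B)\geq2$ such that, if the fibres of $V$ are $r_0$-connected and of dimension at least $r_0$, then $W\mapsto[W]$ is a bijection from isomorphism classes onto $\cH_B(\pt)$. If $[W]=0$, a trivialisation of one fibre extends to the family.
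\end{enumerate}
Fact (H3) follows by obstruction theory from Igusa's stability theorem \cite{Ig}, the connectivity estimate recalled in \cite[Section 2.3]{CP}, and Cerf's theorem $\pi_1\cH(\pt)=0$.

Write $W^*$ for $W$ viewed from its other end. For families on a disc of large dimension, define $\iota$ by
\begin{equation}\label{eq:dual}
[W^*]=(-1)^{\dim W}\iota[W].
\end{equation}
By (H2) we have $[(W\times I)^*]=-[W^*]$, so $\iota$ does not depend on the dimension. It is natural in $B$, so it is additive on $\pi_k\cH(\pt)$. Formula \eqref{eq:dual} holds on any constant family $V$ as in (H3), since there every $W$ is the trivial extension of a family on a disc.

\subsection{Torsion}

Let $f:X\to Y$ be a homotopy equivalence of families of compact manifolds, with $Y$ mapping to $M$. Approximate $f$ by an embedding into the interior of $Y\times D^s$, with $s$ large. The complement of a tubular neighbourhood is an $h$-cobordism on the boundary of that neighbourhood, and we call its class $\tau(f)\in\cH_B(M)$. The definition in \cite[Section 2.4]{CP} uses the inverse of this $h$-cobordism, so
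\[w(L)=-\tau(g).\]

\begin{LL}\label{lem:rules}
\begin{enumerate}
\item We have $\tau(f'\circ f)=\tau(f')+\tau(f)$, and $\tau$ vanishes on diffeomorphisms and thickenings. If $Y$ is $X$ with an $h$-cobordism $W$ attached, then $\tau(X\to Y)=[W]$.
\item Let $Y=X\cup Z$ be a union of codimension $0$ submanifolds with corners, meeting in a submanifold $T$. If $T\to X$ is a homotopy equivalence, then so is $Z\to Y$, and $\tau(Z\to Y)=\tau(T\to X)$.
\item If $P$ is closed, then $\tau(f\times\Id_P)=\chi(P)\tau(f)$.
\item Let $F$ be closed and let $f:X\to M\times F$ be a homotopy equivalence of bundles over $M$. Then $\tau(f)=p(\tau(f_{x_0}))$ for $x_0\in M$.
\end{enumerate}
\end{LL}
\begin{proof}
Complements of nested tubular neighbourhoods are stacked, so (1) follows from (H1). In (2), after multiplying by $D^3$, both inclusions attach the same $h$-cobordism. Part (3) is (H2). For (4), choose the embedding fibrewise over $M$. The inverse of the complement is a bundle over $M$ of $h$-cobordisms on the fixed manifold $F\times S^{s-1}$. By \cite[Section 2.5]{CP}, its total space is the product of $M$ with the fibre over $x_0$.
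\end{proof}

For a family of discs $U$ we write $[U]=\tau(\pt\to U)$.

\section{Tubes and their norms}\label{sec:tubes}

\subsection{Trivialised tubes}

\begin{DD}
A \emph{tube} of index $j$ is a $C^1$ function $q:\R^l\to\R$ which is positively homogeneous of degree $2$, has no critical point other than $0$, and is homotopic through such functions to a non-degenerate quadratic form of index $j$. The space $\cT$ is the colimit of the spaces of tubes under adding positive and negative squares.
\end{DD}

Families of tubes may also be defined on vector bundles, and we stabilise freely so that $j$ and $l-j$ are large. Put $T(q)=\{q\leq-\delta\}\cap S^{l-1}$ for small $\delta>0$, after replacing $q$ on the sphere by a $C^1$-close smooth function. A \emph{trivialisation} of a family $q$ is a homotopy equivalence $\theta:T(q)\to S^{j-1}$. We set
\[\tau(q,\theta)=(-1)^j\tau(\theta)\in\cH_B(\pt).\]

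\begin{LL}\label{lem:tubes}
The class $\tau(q,\theta)$ is unchanged by adding squares. If $B=S^k$, it is additive under direct sums, with trivialisations joined, and it takes every value in $\pi_k\cH(\pt)$.
\end{LL}
\begin{proof}
Adding a positive definite form on a vector bundle thickens $T(q)$. So we may assume that $q$ is defined on $\R^j\times\R^{l-j}$ with $l\gg j+\dim B$. By general position, a homotopy inverse of $\theta$ is an embedding isotopic in $S^{l-1}$ to the standard $S^{j-1}$. After an ambient isotopy we reach the normal form
\begin{equation}\label{eq:normal}
T(q)=T_0\cup W,\qquad \tau(q,\theta)=(-1)^{j+1}[W],
\end{equation}
where $T_0$ is a standard tubular neighbourhood of $S^{j-1}$ and $W$ is an $h$-cobordism on $\partial T_0$. Adding a negative square replaces $T(q)$ by $(T(q)\times I)\cup(D^l\times\partial I)$. It replaces $W$ by $W\times I$, attached along $(\partial T_0\times I)\cup(W\times\partial I)$. By (H2) this reverses the sign of $[W]$, while $j$ increases by one.

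For additivity, make the two summands constant and quadratic on opposite hemispheres of $S^k$. Their sum is then a concatenation of their stabilisations. Finally, any family $W$ embeds in a collar of $\partial T_0$, because it has an inverse. Each fibre of $W$ is trivial, so $T_0\cup W$ comes from a family of tubes.
\end{proof}

We will use tubes through the following standard Morse theory. Let $G$ be a family of functions on compact manifolds $\Omega$, and suppose that $G|_{\partial\Omega}$ has no critical value in $[-C,C]$. Using a gradient-like field tangent to $\partial\Omega$, the sublevel sets $X_a=\{G\leq a\}$, for $|a|\leq C$, change by collars between critical values. They change by isotopies under deformations of $G$ that preserve these conditions and keep $a$ regular. If $\nabla(G-q)$ is bounded for a tube $q$, this applies to all large balls $\Omega$. Deforming $G$ to $q$ and flowing radially shows that $X_a$ is a thickening of $T(q)$ when $a$ is below all critical values, and is $\Omega$ minus a collar when $a$ is above them.

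\subsection{The norm}

The \emph{difference} of a tube $q$ on $\R^l$ is the tube $K(v,v')=q(v)-q(v')$, of index $l$. The linear map $\zeta=v-v'$ does not vanish on $T(K)$. Its normalisation, also written $\zeta$, is a trivialisation $T(K)\to S^{l-1}$: this is clear for a quadratic form and persists under homotopy.

\begin{DD}
The \emph{norm} of a family $q$ is $\Nm(q)=\tau(K,\zeta)$. We put $\cN_k=\Nm(\pi_k\cT)$.
\end{DD}

\begin{PP}\label{prop:norm}
Let $B=S^k$.
\begin{enumerate}
\item $\Nm$ is a homomorphism $\pi_k\cT\to\pi_k\cH(\pt)$ and is additive under direct sums. It vanishes on families of quadratic forms, and $\Nm(-q)=\Nm(q)$.
\item If $q$ has a trivialisation $\theta$, then $\Nm(q)=(1+\iota)\tau(q,\theta)$.
\item We have $\iota^2=1$ and $\operatorname{im}(1+\iota)\subset\cN_k\subset\ker(1-\iota)$. The group $\cN_k$ is finite.
\end{enumerate}
\end{PP}
\begin{proof}
(1) Additivity follows from Lemma~\ref{lem:tubes}. For quadratic forms, $T(K)$ thickens a sphere bundle on which $\zeta$ is a diffeomorphism. Exchanging $v$ and $v'$ gives the last claim.

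(2) Use the normal form \eqref{eq:normal}. Up to a collar, $T(-q)\cup W$ is the complement of $T_0$, which thickens $S^{l-j-1}$. So the projection to $\R^{l-j}$ gives a trivialisation $\theta'$ of $-q$. As $\dim W=l-1$,
\[\tau(-q,\theta')=(-1)^{l-j}[W^*]=(-1)^{j+1}\iota[W]=\iota\,\tau(q,\theta).\]
The join $S^{j-1}*T(-q)$ includes into $\{K<0\}$ by a homotopy equivalence. On it, $\zeta$ is linearly homotopic to the join of $\theta$ and $-\theta'$. Now apply additivity.

(3) For any $q$, apply (1) and (2) to the trivialised tube $(K,\zeta)$. This gives $2\Nm(q)=\Nm(K)=(1+\iota)\Nm(q)$, so $\iota\Nm(q)=\Nm(q)$. By (2) and Lemma~\ref{lem:tubes}, $\cN_k$ contains the image of $1+\iota$. Hence $\iota(1+\iota)=1+\iota$, that is, $\iota^2=1$.

Waldhausen \cite{Wal} constructed a fibre sequence
\begin{equation}\label{eq:wald}
\cH(\pt)\to\cT\to BG;
\end{equation}
see \cite[Section 3.6]{AIS} for our model of $\cT$. The groups $\pi_k\cT$ are finitely generated \cite{Dw,WJR}, and the map $BO\to\cT$ given by quadratic forms is a rational equivalence \cite{Bo}. Since $\Nm$ vanishes on $\pi_kBO$, its image is finite.
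\end{proof}

\begin{LL}\label{lem:derivative}
Let $q$ be a family of tubes on $\R^l$ over $S^k$, with $l\geq r_0+2$. The family $d=\nabla q/|\nabla q|$ of self-equivalences of $S^{l-1}$ has $\tau(d)=0$.
\end{LL}
\begin{proof}
Split $S^{2l-1}$ into $T^-=\{K\leq\delta\}$ and $T^+=\{K\geq\delta\}$. The diagonal sphere $\Delta$ lies in $T^-$. The push-off $v\mapsto(v-t\nabla q(v),v+t\nabla q(v))$ moves it into $T(K)$, and its composite with $\zeta$ is $-d$. So the complement $W$ of a tubular neighbourhood of $\Delta$ in $T^-$ is an $h$-cobordism on $S^{l-1}\times S^{l-1}$, and
\[\tau(d)=[W]+(-1)^l\Nm(q).\]
On the other hand, $T^+\cup W$ thickens the antidiagonal, so $\tau(\zeta|_{T^+})=[W^*]=-\iota[W]$. Exchanging $v$ and $v'$ gives $\tau(\zeta|_{T^+})=(-1)^l\Nm(q)$. Since $\iota$ is an involution fixing $\Nm(q)$, we get $[W]=-(-1)^l\Nm(q)$.
\end{proof}

\section{Generating functions and the upper bound}

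Let $L$ be a family of nearby Lagrangians over $B$. By \cite{ACGK,AACK}, in the parametrised form of \cite[Section 5.1]{CP}, it has a twisted generating function of tube type. This consists of a finite ordered open cover $(O_i)$ of $M\times B$, generating functions $f_i:O_i\times\R^{l_i}\to\R$ for $L$, and fibrewise non-degenerate quadratic forms $q_{ij}$ with $f_i\oplus q_{ij}=f_j$ for $i<j$. On each fibre, $f_i$ differs from a tube $q_i$ by a function with bounded gradient. Restricting the data $(q_i,q_{ij})$ to $\{x_0\}\times B$ gives a \emph{twisted tube} $\fq$.

We untwist the difference function explicitly. Choose $l\geq\max l_i$, and let $K_i$ be the difference function of $f_i\oplus|\cdot|^2$ on $\R^l\times\R^l$, in the coordinates $u=v+v'$ and $\zeta=v-v'$. If $q_{ij}(v)=\langle A_{ij}v,v\rangle$, then $q_{ij}(v)-q_{ij}(v')=\langle A_{ij}u,\zeta\rangle$. Therefore
\[K_j(u,\zeta)=K_i(g_{ij}u,\zeta),\qquad g_{ij}=\Id_{l_i}\oplus A_{ij}\oplus\Id_{l-l_j}.\]
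The $g_{ij}$ form a cocycle and define a vector bundle $E$. The $K_i$ glue to a function $K$ on $E\oplus\R^l$, on which $\zeta$ is still defined. Applied to $\fq$, the same construction gives an untwisted tube with trivialisation $\zeta$, and we define $\Nm(\fq)$ to be its torsion. By Lemma~\ref{lem:tubes}, this does not depend on $l$ and is invariant under stabilisation, refinement and homotopy.

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
Since $L$ is embedded, the critical locus of $K$ is a copy of $L$ in $\{\zeta=0\}$, at level $0$. Near it,
\[K=\langle s,\zeta\rangle+O(|\zeta|^3),\]
where $s$ is a function on $E$ vanishing transversely along $L$. So $K$ is Morse--Bott, and $\zeta$ trivialises its negative bundle.

Consider the sublevel sets $X_a$ of $K$ in a large disc bundle of $E\oplus\R^l$. As $0$ is the only critical value, $X_1$ is a thickening of $M$, and $X_{-1}$ is a thickening of the bundle over $M$ of the sets $T(\cdot)$ for the difference tubes. Let $\pi$ be the projection to $M$. By Lemma~\ref{lem:rules}(4), the equivalence $(\pi,\zeta):X_{-1}\to M\times S^{l-1}$ has torsion $(-1)^lp(\Nm(\fq))$.

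Up to collars, $X_1$ is $X_{-1}$ with a handle attached. The handle is a thickening of $L$, and its attaching region is a thickening of $L\times S^{l-1}$. Let $h:L\times S^{l-1}\to X_{-1}$ be the attaching map. Then $(\pi,\zeta)\circ h\simeq g\times\Id$, because $\zeta\neq0$ wherever $K<0$. So $h$ is a homotopy equivalence, and $\tau(h)=\tau(g)$ by Lemma~\ref{lem:rules}(2). Parts (1) and (3) of that lemma give
\[\tau(g)+(-1)^lp(\Nm(\fq))=\chi(S^{l-1})\tau(g)=(1-(-1)^l)\tau(g).\]
Hence $w(L)=-\tau(g)=p(\Nm(\fq))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
The stated properties of $\cN_k$ are in Proposition~\ref{prop:norm}. Let $B=S^k$. Up to stabilisation, refinement and homotopy, twisted tubes are classified by a space $B(\cT,\mathcal Q)$. Forgetting the $q_i$ gives a map $B(\cT,\mathcal Q)\to\mathrm U/\mathrm O$, whose homotopy fibre is a union of copies of $\cT$; see \cite{ACGK,AACK}.

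The total space of our family is a nearby Lagrangian in $T^*(M\times S^k)$. For it, the resulting map $M\times S^k\to\mathrm U/\mathrm O$ corresponds to the stable Gauss map, and so vanishes on homotopy groups \cite[Theorem A and Section 2]{ACGK}. Thus $\fq$ is equivalent to an untwisted family, and $\Nm(\fq)\in\cN_k$. The result follows from Theorem~\ref{thm:formula} and $p\simeq\chi(M)\cdot i$.
\end{proof}

\section{Realising norms by Lagrangian spheres}

\begin{TT}\label{thm:sphere}
Let $q$ be a family of tubes over $S^k$. For all large even $n$ there is a family $L$ over $S^k$ of Lagrangian spheres in $T^*S^n$, each Hamiltonian isotopic to the zero section, such that $w(L)$ maps to $2\Nm(q)$ under $\cH(S^n)\to\cH(\pt)$.
\end{TT}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2) from Theorem~\ref{thm:sphere}]
Let $\pi:M\to S^n$ be a bundle with fibre $F$. If $n$ is odd, then $\chi(M)=0$ and there is nothing to prove. Otherwise, take $L$ as in Theorem~\ref{thm:sphere} and let $\fq$ be its twisted tube. Theorem~\ref{thm:formula} gives $2\Nm(\fq)=2\Nm(q)$. The pull-back $\pi^*L$ is a family in $\cL_0(M)$. It is generated by the pulled-back generating function, so it has the same twisted tube. Hence
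\[w(\pi^*L)=2\chi(F)\,i_*\Nm(\fq)=\chi(M)\,i_*\Nm(q).\]
Since $\cN_k$ is finite, one bound $n_k$ works for all its elements.
\end{proof}

To prove Theorem~\ref{thm:sphere}, we construct two Lagrangian sheets in $T^*\R^n$ and cancel all their intersections except those over the unit ball. We then join the sheets far away, which gives an immersed sphere. Finally we place its two parts over the unit ball in opposite hemispheres of $S^n$.

\subsection{Two sheets}

We may assume that $q$ is defined on $\R^l$ with $l\geq r_0+2$, is smooth away from $0$, and is a quadratic form at the basepoint $b_0$. We smooth it inside the unit ball without changing it at $b_0$. Write $n=l+m$ and $m=2l+e$, and assume $e\geq2r_0+4$.

\begin{LL}\label{lem:sigma}
There is a family of smooth functions $\sigma_1:\R^l\to[0,\infty)$, equal to $|v|^2$ at $b_0$, such that
\begin{enumerate}
\item $U=\{\sigma_1\leq1\}$ is a family of discs with $[U]=\Nm(q)$;
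\item outside the interior of $U$, the function $\sigma_1$ has no critical point and $\sigma_1(2v)=4\sigma_1(v)$.
\end{enumerate}
\end{LL}
\begin{proof}
By (H3) there is a family of $h$-cobordisms on $S^{l-1}$ with class $\Nm(q)$. Using its inverse, embed it in an annulus. This gives discs $U$ with $[U]=\Nm(q)$ lying between the balls of radii $3/4$ and $5/4$, and we may take $U$ to be the unit ball at $b_0$. The $h$-cobordism between $U$ and its dilation $2U$ has class $[2U]-[U]=0$, so it is trivial by (H3). Choose on it a function from $1$ to $4$ without critical points, whose germs at the two ends match under scaling. Extend it outwards by scaling, and inwards with values in $[0,1)$. All choices can be made standard at $b_0$.
\end{proof}

In particular $\sigma_1$ and $|\nabla\sigma_1|^2$ are comparable to $|v|^2$ at infinity. Fix a smooth radial function $\psi_0$ on $\R^l$ which equals $|x|^2-8$ for $|x|\leq2$, vanishes for $|x|\geq3$, and has positive radial derivative for $0<|x|<3$. Put
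\[\sigma=\eps\sigma_1,\qquad\psi=c\psi_0.\]
We take $\eps$ small and then $c$ large, uniformly in $b$. There is a constant $\Lambda$, independent of both, such that $|v|\leq\Lambda$ whenever $|\nabla(q+s\sigma)(v)|\leq3$ for some $s\in[0,1]$.

Use coordinates $(x,y)$ on $\R^n=\R^l\times\R^m$, and define embedded Lagrangians in $T^*\R^n$ by
\begin{align*}
\Gamma_0&=\{x=\nabla q(v),\ p_x=-v,\ p_y=0\},\\
\Gamma_1&=\{x=\nabla(q+\sigma)(v),\ p_x=-v+\nabla\psi(x),\ p_y=2cy\}.
\end{align*}
Over the boundary of the unit ball $D^n$, the radial momentum $p_r$ is at most $\Lambda$ on $\Gamma_0$ and at least $2c-\Lambda$ on $\Gamma_1$. So, over $\partial D^n$,
\begin{equation}\label{eq:wall}
p_r<c\ \text{ on }\Gamma_0,\qquad p_r>c\ \text{ on }\Gamma_1.
\end{equation}

\subsection{Making both sheets graphical}

Let $Q(z)=|z_+|^2-|z_-|^2$ be a form on $\R^e$ with index and coindex at least $r_0+2$. On a second copy of $\R^n$, with coordinates $(x,v,v',z)$, put
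\[F_0=q(v')-\langle x,v'\rangle,\qquad F_1=(q+\sigma)(v)-\langle x,v\rangle+\psi(x)+Q(z).\]

\begin{LL}\label{lem:graph}
Let $\mathcal K\subset T^*\R^n$ be a compact set lying over $\{|x|\geq2\}$. There is a symplectomorphism $\Phi$, independent of $b$, taking $\Gamma_0$ and $\Gamma_1$ to the graphs of $dF_0$ and $dF_1$. It preserves $x$ on $\{y=p_y=0\}$, and $\Phi^{-1}(\mathcal K)$ contains no point over $D^n$.
\end{LL}
\begin{proof}
Write $y=(y_1,y_2,y_3)\in\R^l\times\R^l\times\R^e$, with momenta $p_1,p_2,p_3$. For $\alpha>0$, introduce linear symplectic coordinates
\[v=\alpha(2cy_1-p_1),\quad \eta_1=\frac{p_1}{2c\alpha},\qquad v'=\alpha p_2,\quad\eta_2=\frac{p_2-2cy_2}{2c\alpha}.\]
On the last factor choose linear symplectic coordinates $(z,\eta_3)$ in which the transverse planes $p_3=0$ and $p_3=2cy_3$ are $\eta_3=0$ and $\eta_3=\nabla Q(z)$. Then
\[\{p_y=0\}=\{\eta_1=v'=\eta_3=0\},\qquad\{p_y=2cy\}=\{v=\eta_2=0,\ \eta_3=\nabla Q(z)\}.\]

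Let $s_1$ be the symplectic shear $(x,v)\mapsto(x-\eta_1,v-p_x)$, fixing the other coordinates. Let $s_2$ be the shear $(x,v')\mapsto(x-\eta_2,v'-p_x)$. For any function $f$, the map $s_1$ takes
\[\{(x,p_x)=(\nabla f(u),-u):u\in\R^l\}\times\{v=0\}\]
to the graph of the differential of $f(v)-\langle x,v\rangle$. It also preserves every set of the form $A\times\{\eta_1=0\}$. The map $s_2$ has the corresponding properties. If $t_\psi$ is the fibre translation by $d\psi$, it follows that $\Psi=s_2t_\psi s_1t_\psi^{-1}$ takes the two sheets to the required graphs. Let $\Phi$ be the change of coordinates followed by $\Psi$.

The map $\Psi$ does not depend on $\alpha$. It preserves the subspace $\{\eta_1=\eta_2=0\}$ and the function $x$ on it. So the compact set $\Psi^{-1}(\mathcal K)$ misses $\{|x|\leq1,\ \eta_1=\eta_2=0\}$. Now
\[\eta_1=\frac{y_1}{\alpha}-\frac{v}{2c\alpha^2},\qquad\eta_2=\frac{v'}{2c\alpha^2}-\frac{y_2}{\alpha}.\]
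For points over $D^n$ with $v,v'$ bounded, these tend uniformly to $0$ as $\alpha\to\infty$. So any large $\alpha$ works.
\end{proof}

\subsection{Cancelling intersections}

The intersections of the sheets correspond to the critical points of
\[G=F_1-F_0=\sigma(v)+q(v)-q(v')-\langle x,v-v'\rangle+\psi(x)+Q(z).\]
These are the solutions of
\[\nabla(q+\sigma)(v)=x=\nabla q(v'),\qquad z=0,\qquad v-v'=\nabla\psi(x).\]
Call a critical point \emph{central} if $|x|\leq2$. It then has $|x|\leq\Lambda/c$, so the corresponding intersection lies over the interior of $D^n$.

The level $-c$ separates the central critical points from the others. Indeed, at a critical point of $G$ restricted to a fibre $\{x\}\times\R^m$ with $|x|\leq3$, we have $G=\psi(x)+O(1)$, uniformly in $c$. For $|x|\leq2$, all these fibrewise critical values are therefore below $-c$. A critical point of $G$ with $2<|x|<3$ has $|\nabla\psi_0(x)|\leq2\Lambda/c$, so $|x|$ is close to $3$ and $G>-c$. One with $|x|\geq3$ has $v=v'$ and $G=\sigma(v)\geq0$.

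At $b_0$ there is no non-central critical point. There $v-v'$ is obtained from $x$ by a negative definite matrix, whereas $\nabla\psi(x)$ is a non-negative multiple of $x$.

\begin{PP}\label{prop:cancel}
There is a family of functions $G'$ whose only critical points are the central critical points of $G$. It agrees with $G$ outside a compact subset of $\{|x|>2\}$, and everywhere at $b_0$.
\end{PP}
\begin{proof}
\emph{Step 1: compact sublevel sets.} Put $\zeta=v-v'$ and $J=\int_0^1\nabla q(v'+s\zeta)\,ds$, so that $q(v)-q(v')=\langle J,\zeta\rangle$. Set
\[\xi=J-x,\qquad a_\pm=\big(\tfrac12(\zeta\pm\xi),z_\pm\big).\]
The Hessian of $q$ is bounded, so $(v,a_+,a_-)$ are bi-Lipschitz coordinates. In them $G=G^0+\psi$, where $\psi$ and its gradient are bounded. We use $G^0$ together with a proper function $\varrho$:
\[G^0=\sigma(v)+|a_+|^2-|a_-|^2,\qquad\varrho=\sigma(v)+|a_+|^2+|a_-|^2.\]
Choose $C>9c$ so that all critical values of $G^0+s\psi$, for $s\in[0,1]$, lie in $(-C,C)$. We claim that, where $\varrho$ is large:
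\begin{enumerate}
\item[(a)] $d(G^0+s\psi)$ and $d\varrho$ are independent on $\{|G^0+s\psi|\leq C\}$;
\item[(b)] on $\{|G|\leq C,\ |x|\leq2\}$, the forms $dG$ and $d\varrho$ are independent along the fibres of $x$.
\end{enumerate}
Let $t$ be the distance to the origin. In each case the first differential has norm at least a constant times $t$, and the second has norm $O(t)$. In (b) these constants are independent of $\eps$ and $c$. So it suffices to find a vector field $Z$ along which $\varrho$ has derivative at least a constant times $t^2$, while the derivative of the other function is a sufficiently small multiple of $t^2$.

For (a), add the Euler field in $a_\pm$ to a field in $v$ which equals $2\sigma\nabla\sigma/|\nabla\sigma|^2$ outside $U$. Then $Z\varrho=2\varrho+O(1)$ and $Z(G^0+s\psi)=O(t)$. For (b), take the Euler field in $(v,v',z)$. Since $ZJ=J+O(1)$,
\[ZG=O(\eps t^2)+o(t^2),\qquad Z\varrho=|\xi|^2+|\zeta|^2+2|z|^2+O(\eps t^2)+o(t^2).\]
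As $J=\nabla q(v)+O(|\zeta|)$, the main term of $Z\varrho$ is comparable to $t^2$. This proves the claim for small $\eps$.

Fix a large $R$ and put $X_a=\{G\leq a,\ \varrho\leq R^2\}$ for $|a|\leq C$. By (a), the Morse theory of Section~\ref{sec:tubes} applies to these sets.

\emph{Step 2: the inclusion $X_{-c}\to X_C$ is a homotopy equivalence with zero torsion.} Let $\theta=(\zeta,z_-)$, with values in $\R^j$ where $j=l+\dim z_-$. We have $G^0\geq0$ on $\{\theta=0\}$, so $\theta$ does not vanish where $G^0+s\psi<-8c$.

To describe $X_{\pm C}$, deform $G$ to $G^0$ through the functions $G^0+s\psi$. Then $X_C$ is $\{\varrho\leq R^2\}$ minus a collar, which is a thickening of $U$. The set $X_{-C}$ becomes
\[\{\sigma+|a_+|^2+C\leq|a_-|^2\leq R^2-\sigma-|a_+|^2\},\]
a thickening of $S^{j-1}\times U$. On it, $\theta$ is linearly homotopic to $a_-$. By Lemma~\ref{lem:rules}(3),
\begin{equation}\label{eq:outer}
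\tau(\pt\to X_C)=[U],\qquad\tau(\theta|_{X_{-C}})=-\chi(S^{j-1})[U].
\end{equation}

Next consider the central critical points. Put $\tilde x=\sqrt c\,x$ and
\[H=q(v)-q(v')+|\tilde x|^2+Q(z).\]
At infinity, $H$ is a stabilisation of the difference tube of $q$. Choose $C_1$ so that its critical values lie in $(-C_1,C_1)$. Then choose a ball $\Omega_0$ in the coordinates $(\tilde x,v,v',z)$, of radius greater than $2\Lambda+1$, which contains its critical points and is large enough that $H|_{\partial\Omega_0}$ has no critical value in $[-C_1,C_1]$. These choices do not depend on $\eps$ or $c$. For small $\eps$ and large $c$, the ball lies in $\{|x|<2\}$, contains the central critical points, and on it
\[G+8c-H=\sigma(v)-c^{-1/2}\langle\tilde x,\zeta\rangle\]
is $C^1$-small.

Write $X_\pm=X_{-8c\pm C_1}$. Then $X_-$ differs from $X_{-C}$ by a collar, and $X_+$ from $X_{-c}$. Deforming $G+8c$ to $H$ on $\Omega_0$ shows that $X_+\cap\Omega_0$ is a trivial family of discs. By Lemma~\ref{lem:tubes} it also shows that $\theta$ is an equivalence on $X_-\cap\Omega_0$, with
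\begin{equation}\label{eq:inner}
\tau(\theta|_{X_-\cap\Omega_0})=(-1)^j\Nm(q).
\end{equation}
So $X_-\cap\Omega_0\to X_-$ is an equivalence. Flowing along a gradient-like field tangent to $\partial\Omega_0$ shows that $X_+$ is $X_-\cup(X_+\cap\Omega_0)$ with a collar attached. By Lemma~\ref{lem:rules}(2), $X_{-c}$ is contractible, and by \eqref{eq:outer} and \eqref{eq:inner},
\[\tau(\pt\to X_{-c})=\tau(X_-\cap\Omega_0\to X_-)=(-1)^j\Nm(q)+\chi(S^{j-1})[U].\]
Therefore
\[\tau(X_{-c}\to X_C)=[U]-(-1)^j\Nm(q)-(1-(-1)^j)[U]=(-1)^j\big([U]-\Nm(q)\big).\]
This is zero by the choice of $U$ in Lemma~\ref{lem:sigma}.

\emph{Step 3: cancellation.} Let
\[W=\{-c\leq G\leq C,\ \varrho\leq R^2,\ |x|\geq2\}.\]
It contains all non-central critical points in its interior. Over $|x|\leq2$ there is no fibrewise critical value in $[-c,C]$. Together with (a) and (b), this gives a gradient-like field which is tangent to $\{\varrho=R^2\}$ and, over $|x|\leq2$, to the fibres of $x$. So $W$ is a family of cobordisms with product sides, and $X_C$ is obtained from $X_{-c}$ by attaching a trivial extension of $W$.

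We claim that $W$ and its two ends are $r_0$-connected. By (a) and (b) we may drop the condition $\varrho\leq R^2$ without changing their homotopy types. Split off from $Q$ a summand $\langle z',z''\rangle$ with $z',z''\in\R^{r_0+2}$. The locus $z'=0$ is a submanifold of codimension $r_0+2$. On its complement the condition on $G$ is an affine condition on $z''$, so this complement is homotopy equivalent to $S^{l-1}\times S^{r_0+1}$. This proves the claim.

By Step 2 and Poincar\'e duality, $W$ is now a family of $h$-cobordisms with $[W]=0$. By (H3) it has a trivialisation which extends the one given by the gradient flow at $b_0$. Replace $G$ on $W$ by the height function of this trivialisation, adjusted in collars to agree with $G$ near $\partial W$.
\end{proof}

\subsection{Closing up}

Choose a compact set $\mathcal K$ over $\{|x|\geq2\}$ outside which the graphs of $dF_1$ and $d(F_0+G')$ agree, and take $\Phi$ from Lemma~\ref{lem:graph}. Replace $\Gamma_1$ by the preimage under $\Phi$ of the graph of $d(F_0+G')$. This changes $\Gamma_1$ only in a compact set containing no point over $D^n$. The new sheet is embedded, and it meets $\Gamma_0$ only over the interior of $D^n$.

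For large $|y|$ this sheet is still the fibre translate by $d\psi$ of
\[\{x=\nabla(q+\sigma)(v),\ p_x=-v,\ p_y=2cy\}.\]
Replace $\psi$ there by $\lambda(|y|)\psi(x)$, where $\lambda$ decreases from $1$ to $0$ beyond the previous modification. As $\psi\leq0$, we have $\langle p_y,y\rangle>0$ in this region. So the sheet stays embedded and gains no intersection with $\Gamma_0$. Call it $\Gamma_1'$.

Now regard $T^*\R^n$ as the cotangent bundle of the space with coordinates $(v,y)$, where $v=-p_x$ has momentum $x$. Then $\Gamma_0$ is the graph of $dq$. Outside a compact set, $\Gamma_1'$ is the graph of $d(q+\rho)$, where
\[\rho=\sigma(v)+c|y|^2\]
is proper and has no large critical value. We join the sheets as in Lagrangian surgery \cite{Po}. For large $C'$, let $\gamma\subset\R\times[0,1]$ be a smooth embedded curve made of the two rays $(-\infty,C']\times\{0,1\}$ and an arc in $[C',C'+1]\times[0,1]$. Let $L$ consist of the parts of $\Gamma_0$ and $\Gamma_1'$ over $\{\rho\leq C'\}$, together with the cap
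\begin{equation}\label{eq:cap}
\{(v,y;\ dq+s\,d\rho):(\rho(v,y),s)\in\gamma,\ \rho\geq C'\}.
\end{equation}
The cap is Lagrangian because $\gamma$ is one-dimensional, and it is embedded because $d\rho\neq0$ on it. For large $C'$ it avoids all previous modifications and has no point over $D^n$. So $L$ is a family of immersed Lagrangian spheres, with double points only over the interior of $D^n$. As a smooth bundle,
\begin{equation}\label{eq:bundle}
L\cong\partial(U'\times I),\qquad U'=\{\rho\leq C'\},
\end{equation}
and $U'$ is a thickening of $U$.

\begin{LL}\label{lem:unfold}
Let $L$ be a compact family of closed immersed Lagrangians in $T^*\R^n$, with double points only over the interior of $D^n$. Suppose that over $D^n$ it is the union of two embedded pieces satisfying \eqref{eq:wall}. Then $L$ admits a family of Lagrangian embeddings in $T^*S^n$. Over a fixed open disc in $S^n$, its projection is that of the first piece to the interior of $D^n$. The construction is $O(n)$-equivariant.
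\end{LL}
\begin{proof}
In polar coordinates, the part of $T^*\R^n$ over $\{r\geq1\}$ is $T^*S^{n-1}\times\{(r,p_r):r\geq1\}$. By \eqref{eq:wall} and compactness, the projection of $L$ to this half-plane lies in a half-annulus $A$ centred at $(1,c)$. Choose a submersion $s:A\to[0,1]$ whose level sets are arcs from the inner to the outer boundary, with $s=r-1$ near the lower straight edge and $s=2-r$ near the upper one. Integrating along the arcs gives a function $p_s$ with $ds\wedge dp_s=dr\wedge dp_r$. Then $(s,p_s)$ is a symplectic embedding $A\to T^*[0,1]$.

Write $S^n=D^n\cup(S^{n-1}\times[0,1])\cup D^n$. Use $(s,p_s)$ to embed the part of $L$ over $\{r\geq1\}$ over the middle cylinder. Place the two remaining pieces over the two discs. Near the lower edge $p_s-p_r$ is a function of $r$, and near the upper edge so is $p_s+p_r$. Hence the three maps fit together after translating the pieces over the discs by radial exact $1$-forms.
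\end{proof}

From now on $L$ is the resulting family in $T^*S^n$. Its members are simply connected, hence exact.

\subsection{Proof of Theorem~\ref{thm:sphere}}

We first show that $L$ lies in $\cL_0(S^n)$. At $b_0$ we have $G'=G$, $\sigma=\eps|v|^2$ and $q=\frac12\langle Sv,v\rangle$. Put $X=(x,y)$ and $S_s=-(S+2\eps s)^{-1}\oplus2cs\,\Id$. The derivative $\dot S_s$ is positive definite. Before Lemma~\ref{lem:unfold} is applied, the Lagrangian is
\[\{(X,S_sX):(\tfrac12\langle\dot S_sX,X\rangle,s)\in\gamma\},\]
with the sheet $s=1$ translated by $d(\lambda\psi)$. Deform $S_s$ linearly to $2cs\,\Id$, and $\lambda\psi$ linearly to $0$. Positivity of $\dot S_s$ and \eqref{eq:wall} are convex conditions, and $\lambda\psi$ has non-negative radial derivative. So, for $C'$ large, the only double point throughout lies over $X=0$, and Lemma~\ref{lem:unfold} applies to the whole deformation.

At the end we have the $O(n)$-orbit of an embedded arc in the cotangent bundle of a meridian, which is graphical near the poles. Straightening the arc gives the graph of an exact form, and we scale this to the zero section. As $S^k$ is connected, every member of $L$ is therefore Hamiltonian isotopic to the zero section.

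It remains to compute the torsion, which we push forward to $\cH(\pt)$. Remove a small ball around $(0,\frac12)$ from $U'\times I$. By \eqref{eq:bundle}, this leaves an $h$-cobordism $W$ from $S^n$ to $L$, of odd dimension $n+1$, with $[W]=[U]=\Nm(q)$. It induces an equivalence $g_0:L\to S^n$, and by \eqref{eq:dual} and Proposition~\ref{prop:norm},
\[\tau(g_0)=[W^*]-[W]=-(1+\iota)\Nm(q)=-2\Nm(q).\]

Up to homotopy, a family of maps to $S^n$ is determined by its restriction over an open disc. The map $g_0$ is thus the collapse onto a ball in the face $U'\times\{0\}$. By Lemma~\ref{lem:unfold}, the projection $g$ is determined by the proper map $(v,y)\mapsto(\nabla q(v),y)$ on that face. So, up to a fixed diffeomorphism of $S^n$, we have $g\simeq d\circ g_0$, where $d$ is the normalised gradient of the stabilisation of $q$ by $m+1$ positive squares. By Lemma~\ref{lem:derivative}, $\tau(d)=0$. Hence $w(L)=-\tau(g)$ pushes forward to $2\Nm(q)$. \qed

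\section{The groups $\cN_k$}

The stable parametrised $h$-cobordism theorem \cite{WJR} identifies $\pi_k\cH(\pt)$ with $\pi_{k+1}\mathrm{Wh}^{\Diff}(\pt)$, where $A(\pt)\simeq\mathbb S\vee\mathrm{Wh}^{\Diff}(\pt)$. Up to an overall sign, $\iota$ corresponds to the Spanier--Whitehead duality involution on $A(\pt)$, and the linearisation $A(\pt)\to K(\Z)$ carries this to the usual duality; see \cite{Vo} and \cite[Section 5]{ME}.

Linearisation is a rational equivalence, and duality acts by $-1$ on $K_5(\Z)\otimes\mathbb Q\neq0$. Since $1+\iota$ has finite image by Proposition~\ref{prop:norm}, the overall sign is $+$.

Let $\ell$ be an odd prime. The map $\mathbb S\to H\Z$ is $\ell$-locally $(2\ell-3)$-connected, so linearisation gives an equivariant isomorphism
\begin{equation}\label{eq:linear}
\pi_k\cH(\pt)_{(\ell)}\cong K_{k+1}(\Z)_{(\ell)}\qquad\text{for }k+1<2\ell-3.
\end{equation}
For $a\geq2$ we have $K_{2a-2}(\Z)_{(\ell)}\cong H^2_{\text{\'et}}(\Z[1/\ell];\Z_\ell(a))$, and duality acts on this group by $(-1)^a$; see \cite[Chapter VI]{We} and \cite[Section 2]{FGV}.

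\begin{proof}[Proof of Corollary~\ref{cor:vanish}]
By Theorem~\ref{thm:main}(1) it suffices to show that $\cN_k=0$ for $1\leq k\leq8$; the case $k=0$ is \cite{AK}. The map $BO\to\cT$ lies over $BG$. On the fibres in \eqref{eq:wald} it induces the Hatcher--Waldhausen map $G/O\to\cH(\pt)$, which is $2$-locally $8$-connected by Rognes \cite[Section 5]{Ro}. So $\pi_kBO\to\pi_k\cT$ is $2$-locally onto for $k\leq8$, and $\cN_k$ has odd order. In this range, odd torsion in $\pi_k\cH(\pt)$ could come only from $K_4(\Z)$ or $K_8(\Z)$ \cite{BM}. Duality acts on these by $-1$, whereas it fixes $\cN_k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonzero}]
Up to a power of $2$, the order of $K_{4j-2}(\Z)$ is the numerator of $B_{2j}/4j$ \cite[Chapter VI]{We}. So this group has $\ell$-torsion, and duality fixes its $\ell$-part. Since $4j-2<2\ell-3$, \eqref{eq:linear} shows that the image of $1+\iota$ on $\pi_k\cH(\pt)$, and hence $\cN_k$, contains an element of order $\ell$. The map $i_*$ is split injective and $\chi(S^n)=2$. Theorem~\ref{thm:main}(2) therefore gives a family $L$ whose torsion has order $\ell$.

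Suppose $L$ were a trivial smooth bundle. Then its torsion would be that of a family of self-equivalences of $S^n$. For large $n$ such families over $S^k$ form the stable stem $\pi_k^s$, which has no $\ell$-torsion because $k<2\ell-3$. This is a contradiction.

The numerator of $B_{12}$ is divisible by $691$, which gives $k=21$. There are infinitely many irregular primes, and only finitely many divide the numerator of a given $B_{2j}$, so infinitely many degrees occur.
\end{proof}

\end{document}
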